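\documentclass[11pt]{amsart}

\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\BA}{\mathbb{A}} \newcommand{\BB}{\mathbb{B}} \newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}} \newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}} \newcommand{\CB}{\mathcal{B}} \newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}} \newcommand{\CP}{\mathcal{P}} \newcommand{\CS}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}} \newcommand{\fb}{\mathfrak{b}} \newcommand{\fc}{\mathfrak{c}}
\newcommand{\ff}{\mathfrak{f}} \newcommand{\fl}{\mathfrak{l}} \newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}} \newcommand{\fp}{\mathfrak{p}} \newcommand{\fL}{\mathfrak{L}}
\newcommand{\Aut}{\operatorname{Aut}} \newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}} \newcommand{\Res}{\operatorname{Res}}
\newcommand{\rank}{\operatorname{rank}}
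\newcommand{\wh}{\widehat}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{subsection}

\begin{document}
\title[Horizontal non-vanishing of Hecke $L$-functions]{Horizontal non-vanishing of anticyclotomic\\ Hecke $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rohrlich proved that all but finitely many anticyclotomic twists of the Hecke $L$-function of a CM elliptic curve vanish to order at most one at the center, provided that they ramify in a fixed finite set of primes. We replace this proviso by the weaker condition that the order of the twist is at least the $(2/3+\varepsilon)$-th power of its conductor, and we prove the result effectively and over every CM field. This gives the Mordell--Weil rank of a CM elliptic curve over the ring class field of conductor $c$ up to $O(c^{2/3+\varepsilon})$, for all prime powers $c$ and for almost all integers $c$.
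\end{abstract}

\maketitle

\section{Introduction}

It is expected that the anticyclotomic twists of a self-dual $L$-function usually vanish at the center to the least order that their root numbers allow. For elliptic curves over $\BQ$ with complex multiplication, following work of Greenberg \cite{Gr}, Rohrlich \cite{Ro} proved this in 1984 for all but finitely many twists unramified outside a fixed finite set. Jia \cite{Jia} extended his theorem to all imaginary quadratic fields. Over CM fields, towers with fixed ramification have been studied in \cite{Hida,Hsieh,BD,BHTY}, and Cornut and Vatsal \cite{CV} treated Rankin--Selberg $L$-functions in such towers. Much less is known in the horizontal direction, where the ramified primes move. When the CM field varies, there are results on canonical Hecke characters \cite{MR,MiY,MaY} and lower bounds for the number of non-vanishing class group twists \cite{MV,BT}. For a fixed Hecke character, the first horizontal question is whether almost all ring class twists of a large prime conductor vanish to minimal order. As far as we know, this was open even for CM elliptic curves over $\BQ$. In this paper we answer it for all CM fields, with a power saving.

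We now fix notation and state the results. Let $K$ be a CM field, $F$ its maximal totally real subfield and $\eta$ the quadratic character of $K/F$. A unitary Hecke character $\lambda$ of $K$ is \emph{self-dual} if $\lambda|_{\BA_F^\times}=\eta$. Then $L(s,\lambda)$ has center $1/2$ and root number $W(\lambda)=\pm1$. The infinite components of $\lambda$ are $(z/|z|)^{k_v}$ with $k_v$ odd. We say that $\lambda$ has \emph{weight one} if all $k_v=\pm1$; this is the weight of the characters of CM abelian varieties. A \emph{ring class character} is a character $\chi$ of finite order of $\BA_K^\times/K^\times\BA_F^\times$. Its conductor is an ideal of $F$, recalled in Section \ref{S2}. Every twist $\lambda\chi$ is again self-dual.

\begin{theorem}\label{main}
Let $\lambda$ be self-dual and let $\varepsilon>0$. There is an effectively computable $C_0=C_0(\lambda,\varepsilon)$ with the following property. Let $\chi$ be a ring class character whose conductor has norm $C\geq C_0$ and whose order is at least $C^{2/3+\varepsilon}$.
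\begin{enumerate}
\item If $W(\lambda\chi)=1$, then $L(1/2,\lambda\chi)\neq0$.
\item If $W(\lambda\chi)=-1$ and $\lambda$ has weight one, then $L'(1/2,\lambda\chi)\neq0$.
\end{enumerate}
\end{theorem}

No assumption is made on the primes dividing the conductor. If $F=\BQ$ and these primes lie in a fixed finite set, then $\chi$ has order $\gg C$, so Theorem \ref{main} contains Rohrlich's theorem. At the other extreme we have the following.

\begin{corollary}\label{prime}
Let $\lambda$ be self-dual of weight one and let $\fp$ be a prime of $F$. Among the $\asymp N\fp$ ring class characters $\chi$ of conductor dividing $\fp$, at most $O_{\lambda,\varepsilon}(N\fp^{2/3+\varepsilon})$ are such that $L(s,\lambda\chi)$ has a multiple zero at $s=1/2$.
\end{corollary}

Now let $E/\BQ$ be an elliptic curve with complex multiplication by an order of $K$, and write $L(E,s+1/2)=L(s,\lambda)$. Let $H_c$ be the ring class field of $K$ of conductor $c$. Let $e(c)$ be the exponent of $\Gal(H_c/K)$, and let $m(c)$ be the number of characters $\chi$ of this group with $W(\lambda\chi)=-1$.

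\begin{theorem}\label{rank}
For all $c\geq1$,
\[\rank E(H_c)=2m(c)+O_{E,\varepsilon}\left(c^{5/3+\varepsilon}/e(c)\right).\]
In particular $\rank E(H_c)=2m(c)+O_{E,\varepsilon}(c^{2/3+\varepsilon})$ for all prime powers $c$, and for all $c$ in a set of density one.
\end{theorem}

For example, if $p$ is a prime, then up to $O(p^{2/3+\varepsilon})$ the rank of $y^2=x^3-x$ over $H_p$ is $p/2$. The rank of $x^3+y^3=1$ over $H_p$ is, up to the same error, $2p/3$ when $p\equiv2\bmod3$ and $0$ when $p\equiv1\bmod3$.

Some condition on the order of $\chi$ is necessary, as quadratic twists of analytic rank at least two show. We do not expect $2/3$ to be the true exponent. Our method does not reach $1/2$, which would be needed for the compositum of all anticyclotomic $\BZ_p$-extensions of an imaginary quadratic field. It also says nothing about modular forms without complex multiplication by $K$.

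Like Rohrlich, we average over the Galois conjugates of $\chi$. He controlled the ideals of small norm in the kernel of $\chi$ by Ridout's theorem, which needs a fixed set of primes. We use instead that the kernel is closed under multiplication. This device is familiar from the study of small fractions in subgroups of $(\BZ/n\BZ)^\times$, see \cite{BKS}. It cannot exclude that all very small primes lie in the kernel, so we insert a mollifier. A mollified Galois average was used by Chinta \cite{Ch} for twists of elliptic curves by Dirichlet characters of prime conductor, with the exponent $7/8$. Here every ideal of $F$ lies in the kernel and derivatives must be treated as well. For these reasons our mollifier involves only primes up to a power of $\log C$. To compare the derivatives of conjugate $L$-functions, we apply the Gross--Zagier formula of Yuan, Zhang and Zhang \cite{YZZ} to a theta series with nebentypus and its own CM field. The resulting Rankin--Selberg $L$-function is a product of two self-dual Hecke $L$-functions. This factorization is used in \cite{BDP}, \cite{BD} and \cite[Proposition 3.1]{Yin}.

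The plan is the following. Section \ref{S2} collects facts about ring class characters and their conjugates. In Section \ref{S3} we deduce the results above from one analytic statement, Proposition \ref{moment}. Section \ref{S4} proves that statement.

\section{Ring class characters}\label{S2}

A bar denotes the conjugation of $K/F$, and $\xi^c(x)=\xi(\bar x)$. The letter $N$ denotes the absolute norm of an ideal in the field to which it belongs. Implied constants may depend on $\lambda$ and $\varepsilon$, and we assume $\varepsilon<1/3$.

For an ideal $\fc$ of $\CO_F$ put $\CO_\fc=\CO_F+\fc\CO_K$ and
\[G_\fc=\wh K^\times/K^\times\wh F^\times\wh\CO_\fc^\times .\]
The conductor of a ring class character $\chi$ is the largest $\fc$ such that $\chi$ factors through $G_\fc$. The natural map
\begin{equation}\label{local}
(\CO_K/\fc\CO_K)^\times/(\CO_F/\fc)^\times\longrightarrow G_\fc
\end{equation}
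has cokernel of order at most the class number of $K$. Its kernel is a quotient of the group of $\alpha\in K^\times/F^\times$ such that $(\alpha)$ comes from an ideal of $F$. That group embeds in the roots of unity of $K$ by $\alpha\mapsto\alpha/\bar\alpha$. Hence $|G_\fc|=N\fc^{1+o(1)}$. For a prime $\fp$, the group $G_\fp$ has order $\asymp N\fp$ and has a cyclic subgroup of bounded index.

Write $\ff_\xi\subset\CO_K$ for the usual conductor of a Hecke character $\xi$. If $\xi$ is self-dual, then $\xi^c=\xi^{-1}$, so $\ff_\xi=\bar\ff_\xi$. Moreover $\ff_\xi$ is then divisible by every prime ramified over $F$. If $\chi$ is a ring class character of conductor $\fc$, then $\ff_\chi$ and $\fc\CO_K$ differ at most by a product of distinct ramified primes. Therefore
\begin{equation}\label{size}
N\ff_{\lambda\chi}\asymp C^2,\qquad C=N\fc .
\end{equation}
If $\fc$ is prime to $\ff_\lambda$, then $W(\lambda\chi)=W(\lambda)W(\chi)\lambda(\ff_\chi)\chi(\ff_\lambda)$. Since $W(\chi)=1$ by \cite{FQ}, this reads
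\begin{equation}\label{sign}
W(\lambda\chi)=W(\lambda)\eta(\fc)\chi(\ff_\lambda).
\end{equation}
Note that the class of $\ff_\lambda$ in $G_\fc$ has order at most $2$.

If $\xi$ is self-dual, then $\xi|\cdot|_K^{1/2}$ is an algebraic Hecke character. Let $\sigma\in\Aut(\BC)$ fix the Galois closure of $K$ pointwise. We define $\xi^\sigma$ by requiring $\xi^\sigma|\cdot|_K^{1/2}=\sigma\circ(\xi|\cdot|_K^{1/2})$ on $\wh K^\times$. It is self-dual, with the same conductor and the same infinite components as $\xi$.

\begin{proposition}\label{conj}
With this notation:
\begin{enumerate}
\item $W(\xi^\sigma)=W(\xi)$;
\item $L(1/2,\xi^\sigma)=0$ if and only if $L(1/2,\xi)=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\rho$ be the representation of the Weil group of $F$ induced from $\xi$. It has dimension $2$ and trivial determinant. So the local constant of $\rho_v\otimes|\cdot|^{1/2}$, taken with the self-dual measure, is a sign independent of the additive character, and $W(\xi)$ is the product of these signs. At finite places local constants commute with $\Aut(\BC)$ \cite[\S5]{De}. The self-dual measure is changed by $\sigma$ at most by a sign, which has no effect in dimension $2$. The infinite places contribute equally to $\xi$ and $\xi^\sigma$. This proves (1).

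The center is a critical point. Part (2) therefore follows from Deligne's conjecture for Hecke characters of CM fields, proved by Blasius \cite{Bl}: critical values divided by suitable non-zero periods are algebraic and are permuted by $\Aut(\BC)$.
\end{proof}

Fix a number field $R\subset\BC$ containing the Galois closure of $K$ and the values of $\lambda|\cdot|_K^{1/2}$ on $\wh K^\times$. Fix $M\geq1$ such that $R\cap\BQ^{\mathrm{ab}}\subset\BQ(\mu_M)$ and $\lambda^M$ is unramified. For a ring class character $\chi$ of order $d$ put
\[J=\{j\in(\BZ/Md\BZ)^\times: j\equiv1\bmod M\},\qquad \xi_j=\lambda\chi^j,\qquad \xi=\xi_1 .\]
For each $j\in J$ there is $\sigma\in\Aut(\BC/R)$ acting on $\mu_{Md}$ as the $j$-th power, and then $\xi_j=\xi^\sigma$. So the $\xi_j$ have a common conductor $\ff=\ff_\xi$ and a common root number.

The character $\chi^M=\xi^M\lambda^{-M}$ is unramified outside $\ff$. For an ideal $\fa$ of $K$ prime to $\ff$, define
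\[w(\fa)=[\BQ(\chi^M(\fa)):\BQ]^{-1}.\]

\begin{lemma}\label{average}
For $\fa,\fb$ prime to $\ff$ we have $w(\fa\fb)\geq w(\fa)w(\fb)$ and
\[\Big|\frac1{|J|}\sum_{j\in J}\xi_j(\fa)\Big|\leq Mw(\fa).\]
\end{lemma}
\begin{proof}
The first claim holds because the degree of a compositum is at most the product of the degrees. For the second, represent $\fa$ by a finite idele $a$ which is $1$ at the primes dividing $\ff$. Then $\xi_j(\fa)=\lambda(a)\zeta^j$, where $\zeta=\chi(a)$ has some order $e\mid d$. The mean of $\zeta^j$ is a product over the prime powers $q^b\,\|\,e$. If $q\nmid M$, the factor has absolute value at most $1/\varphi(q^b)$. If $q\mid M$, it has absolute value $1$ when $q^b\mid M$ and vanishes otherwise. So the mean has absolute value at most $M/\varphi(e)\leq Mw(\fa)$.
\end{proof}

\section{Non-vanishing and ranks}\label{S3}

Keep the notation of Section \ref{S2}, and define $r\in\{0,1\}$ by $W(\xi)=(-1)^r$. The following proposition is proved in Section \ref{S4}.

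\begin{proposition}\label{moment}
There is an effectively computable $C_0(\lambda,\varepsilon)$ such that, if $C\geq C_0$ and $d\geq C^{2/3+\varepsilon}$, then $L^{(r)}(1/2,\xi_j)\neq0$ for some $j\in J$.
\end{proposition}

\subsection{Central values}
For $r=0$, Propositions \ref{moment} and \ref{conj}(2) give Theorem \ref{main}(1). We record a consequence for use with the derivatives.

\begin{lemma}\label{aux}
There is a ring class twist $\xi'$ of $\lambda$ with $L(1/2,\xi')\neq0$.
\end{lemma}
\begin{proof}
Take a prime $\fp$ of $F$ of large norm with $\eta(\fp)=W(\lambda)$. Let $\chi'$ be the square of a character of $G_\fp$ of maximal order. Then $\chi'$ has order $\gg N\fp$ and conductor $\fp$, and $\chi'(\ff_\lambda)=1$. By \eqref{sign}, $W(\lambda\chi')=1$. Now apply Theorem \ref{main}(1).
\end{proof}

\subsection{Central derivatives}
We need the following standard lemma.

\begin{lemma}\label{lift}
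Every ring class character $\theta$ has the form $\nu^c/\nu$ for a Hecke character $\nu$ of $K$ of finite order.
\end{lemma}
\begin{proof}
Let $K^1$ and $\wh K^1$ be the groups of elements of relative norm one. By Hilbert's Theorem 90, $x\mapsto\bar x/x$ identifies $\wh K^\times/K^\times\wh F^\times$ with $\wh K^1/K^1$. So we may view $\theta$ as a character of $\wh K^1/K^1(\wh K^1\cap U)$ for some open subgroup $U\subset\wh\CO_K^\times$.

Every subgroup of finite index in $\CO_F^\times$ contains a congruence subgroup \cite{Che}. Hence there is an open subgroup $U'\subset U$ such that each unit of $F$ which is a norm from $U'$ is the square of an element of $\CO_F^\times\cap U$. Suppose $\alpha u\in\wh K^1$ with $\alpha\in K^\times$ and $u\in U'$. Then $\alpha\bar\alpha=y^2$ with $y\in\CO_F^\times\cap U$, and so $\alpha u=(\alpha/y)(yu)$ lies in $K^1(\wh K^1\cap U)$. Thus $\theta$ is a character of the image of $\wh K^1$ in the finite group $\wh K^\times/K^\times U'$. Any extension $\nu$ to this finite group has the required property.
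\end{proof}

\begin{proposition}\label{deriv}
Suppose that $\lambda$ has weight one and $W(\xi)=-1$. If $L'(1/2,\xi_j)\neq0$ for one $j\in J$, then this holds for every $j\in J$.
\end{proposition}
\begin{proof}
Take $\xi'$ from Lemma \ref{aux}, write $\xi/\xi'=\nu^c/\nu$ by Lemma \ref{lift}, and put $\psi=\xi'\nu^{-1}$. The theta series of $\psi$ generates a cuspidal representation $\pi$ of $\GL_2(\BA_F)$ of parallel weight two. Its central character is $\eta\psi|_{\BA_F^\times}=\nu^{-1}|_{\BA_F^\times}$. Since $\psi\nu=\xi'$ and $\psi\nu^c=\xi$, for every $\sigma\in\Aut(\BC/R)$ we have
\begin{equation}\label{factor}
L(s,\pi^\sigma,\nu^\sigma)=L(s,\xi'^\sigma)L(s,\xi^\sigma).
\end{equation}
This function has root number $-1$. By Proposition \ref{conj}(2), the first factor does not vanish at $1/2$. So it suffices to show that the non-vanishing of $L'(1/2,\pi^\sigma,\nu^\sigma)$ does not depend on $\sigma$.

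We use \cite[Chapters 1 and 3]{YZZ}. The local root numbers of $(\pi,\nu)$ determine a totally definite incoherent quaternion algebra $\BB$ over $\BA_F$. Its Shimura curves parametrize a simple abelian variety $A/F$ whose representation $\pi_A$ has the transfers of the conjugates of $\pi$ as its complex components. Let $T$ be a number field containing $T_0=\operatorname{End}^0(A)$ and the values of $\nu$. For $f_1\in\pi_A$ there is a Heegner point
\[P_\nu(f_1)\in A(K^{\mathrm{ab}})_\BQ\otimes_{T_0}T .\]
For $f_2\in\pi_{A^\vee}$, Theorem 1.2 of \cite{YZZ} is the identity
\begin{equation}\label{GZ}
\langle P_\nu(f_1),P_{\nu^{-1}}(f_2)\rangle_T=
\frac{\zeta_F(2)L'(1/2,\pi_A,\nu)}{4L(1,\eta)^2L(1,\pi_A,\mathrm{ad})}\,\alpha(f_1,f_2)
\end{equation}
in $T\otimes_\BQ\BC$. Here $\alpha$ is the product of the local toric integrals. It is not identically zero, by the Tunnell--Saito theorem and the choice of $\BB$. The components of $L'(1/2,\pi_A,\nu)$ at the embeddings $\iota:T\to\BC$ are the central derivatives of the conjugates of $(\pi,\nu)$.

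Suppose one component is non-zero. Then \eqref{GZ} gives $f_1$ with $P_\nu(f_1)\neq0$. This is a non-zero vector of a $T$-vector space, so it remains non-zero after extension of scalars by any $\iota$. Take for $f_2$ the complex conjugate of $f_1^\iota$, using a polarization to identify $A$ and $A^\vee$ up to isogeny. The $\iota$-component of the left side of \eqref{GZ} is then the Hermitian N\'eron--Tate norm of a non-zero vector, so it is non-zero. Hence every component of $L'(1/2,\pi_A,\nu)$ is non-zero.
\end{proof}

Propositions \ref{moment} and \ref{deriv} give Theorem \ref{main}(2).

\subsection{Prime conductors}
A finite abelian group $G$ of exponent $e$ has a cyclic direct factor of order $e$. So for $d\mid e$ it has at most $d|G|/e$ characters of order $d$. With $\tau$ the divisor function, we get
\begin{equation}\label{few}
\#\{\text{characters of $G$ of order at most $X$}\}\leq\tau(e)X|G|/e .
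\end{equation}
For $G=G_\fp$ the ratio $|G|/e$ is bounded. Theorem \ref{main} and \eqref{few}, applied with $\varepsilon/2$ in place of $\varepsilon$, now give Corollary \ref{prime}.

\subsection{Mordell--Weil ranks}
We prove Theorem \ref{rank}. Here $F=\BQ$ and $G_c=\Gal(H_c/K)$. The theta series $f_\chi$ of the characters $\lambda\chi$ are distinct newforms of weight two and trivial character. Let $H\subset H_c$ be a cyclic extension of $K$ of degree $d$. The $\varphi(d)$ forms $f_\chi$ with $\chi$ cutting out $H$ are permuted by $\Aut(\BC)$. Let $B_H/\BQ$ be the product of the modular abelian varieties attached to their orbits, so that $\dim B_H=\varphi(d)$.

For any field $H'$ between $K$ and $H_c$ we have $L(E/H',s)=\prod_\chi L(f_\chi,s)^2$, where $\chi$ runs over the characters of $\Gal(H'/K)$. By Faltings' isogeny theorem,
\begin{equation}\label{isog}
\Res_{H'/\BQ}E\ \sim\prod_{\substack{H\subset H'\\ H/K\ \mathrm{cyclic}}}B_H^2 .
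\end{equation}

Suppose $d\geq c^{2/3+\varepsilon/2}$ and $c$ is large. The conductor of a character cutting out $H$ divides $c$, and it is large because $d$ is large. So Theorem \ref{main} applies to each such character. The theorems of Gross--Zagier \cite{GZ} and Kolyvagin--Logachev \cite{KL} say that the abelian variety of a weight two newform of trivial character and analytic rank $r\leq1$ has rank $r$ times its dimension. Thus $\rank B_H(\BQ)$ is the number of $\chi$ cutting out $H$ with $W(\lambda\chi)=-1$.

For the remaining $H$ we use a descent. Over $H_1=H(E[2])$, the Kummer map bounds the rank of $E$ by $O([H_1:\BQ]+\log h_1)$, where $h_1$ is the class number of $H_1$. By Minkowski's bound, $\log h_1\ll[H_1:\BQ]+\log|\operatorname{disc}H_1|$. The conductor-discriminant formula and \eqref{isog} then give
\[\rank B_H(\BQ)\leq\rank E(H)\ll d\log(2c)\leq\varphi(d)c^{o(1)}.\]
By \eqref{few}, the sum of $\varphi(d)$ over these $H$ is at most $c^{5/3+\varepsilon/2+o(1)}/e(c)$. Together with \eqref{isog} for $H'=H_c$, this proves the first assertion.

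If $c$ is a prime power, the source of \eqref{local} has a cyclic subgroup of bounded index, so $e(c)\gg c$. Next, all but $o(x)$ integers $c\leq x$ have squarefull part at most $\log x$ and at most $2\log\log x$ prime factors. The number of $c\leq x$ with two prime factors $p\neq q$ such that $\gcd(p-\eta(p),q-\eta(q))>(\log x)^3$ is
\[\ll x\sum_{n>(\log x)^3}\Big(\frac{\log x}{n}\Big)^2\ll\frac{x}{\log x}.\]
The least common multiple of several integers is at least their product divided by the product of their pairwise greatest common divisors. We apply this to the orders $p-\eta(p)$ of the cyclic factors of \eqref{local} with $p\,\|\,c$. It follows that $e(c)\geq c\exp(-O((\log\log x)^3))$ for all but $o(x)$ integers $c\leq x$. Theorem \ref{rank} is proved.

The examples in the introduction follow from \eqref{sign}. For $y^2=x^3-x$ and odd $p$, the group $G_p$ has order $(p-\eta(p))/2$, and the class of $\ff_\lambda=(1+i)^3$ has order $2$. So $m(p)=p/4+O(1)$. For $x^3+y^3=1$ and $p>3$, the group $G_p$ has order $(p-\eta(p))/3$, while $\ff_\lambda=(3)$ and $W(\lambda)=1$. So every $\chi\neq1$ has $W(\lambda\chi)=\eta(p)$.

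\section{The mollified moment}\label{S4}

It remains to prove Proposition \ref{moment}. We assume that $d\geq C^{2/3+\varepsilon}$ and that $C$ is large, and we put $\delta=\varepsilon/3$. All estimates below are effective and uniform in $\chi$, and $o(1)$ refers to $C\to\infty$.

Call an integral ideal $\fa$ of $K$ \emph{primitive} if it is prime to $\bar\fa$. Let $\CP$ be the set of primitive ideals prime to $\ff$, and let $\omega(\fa)$ be the number of distinct primes dividing $\fa$.

\subsection{Ideals of small norm}

\begin{lemma}\label{spacing}
Let $\fm$ be an ideal of $\CO_F$. Each class of $G_\fm$ contains $O(1+X/N\fm)$ primitive ideals prime to $\fm$ of norm at most $X$.
\end{lemma}
\begin{proof}
Fix one such ideal $\fa_1$ in the class, and let $\fa$ be any of them. Represent both by ideles $a_1,a$ which are $1$ at the primes dividing $\fm$. Write $a/a_1=\alpha xu$ with $\alpha\in K^\times$, $x\in\wh F^\times$ and $u\in\wh\CO_\fm^\times$, and put $\gamma_\fa=\alpha/\bar\alpha$. Then $\gamma_\fa$ generates $\fa\bar\fa_1/(\bar\fa\fa_1)$ and has absolute value $1$ in every complex embedding. At the primes dividing $\fm$ it equals $\bar u/u$, so it is congruent to $1$ modulo $\fm$.

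Let $\fa\neq\fb$ be two of our ideals and put $\gamma=\gamma_\fa/\gamma_\fb$. Primitivity gives $\fa/\bar\fa\neq\fb/\bar\fb$, so $\gamma\neq1$. Also $\gamma-1\in\fm(\bar\fa\fb)^{-1}$, and hence $N_{K/\BQ}(\gamma-1)\geq(N\fm/X)^2$. Every conjugate of $\gamma-1$ has absolute value at most $2$. So in one fixed embedding, $|\gamma_\fa-\gamma_\fb|=|\gamma-1|\gg N\fm/X$. The $\gamma_\fa$ are therefore $O(1+X/N\fm)$ points of the unit circle.
\end{proof}

\begin{lemma}\label{window}
If $C^{2/3}\leq X\leq C^{4/3}$, then $\sum_{\fa\in\CP,\,N\fa\leq X}w(\fa)\leq X^{1/2-\delta}$.
\end{lemma}
\begin{proof}
Let $\fm\mid\fc$ be the conductor of $\chi^M$ and let $d'\geq d/M$ be its order. The ideals in $\CP$ are prime to $\fm$, and $w$ depends only on the class in $G_\fm$. For $e\mid d'$ there are $\varphi(e)|G_\fm|/d'$ classes on which $\chi^M$ has order $e$, and on these $w=1/\varphi(e)$. So the sum of $w$ over $G_\fm$ is $\tau(d')|G_\fm|/d'$. By Lemma \ref{spacing}, our sum is at most
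\[C^{o(1)}\,\frac{C+X}{d}\leq C^{-\varepsilon+o(1)}X^{1/2},\]
because $C+X\leq2C^{2/3}X^{1/2}$ in the given range. Finally $X^\delta\leq C^{4\varepsilon/9}$.
\end{proof}

Every number in $[2,C^{4/3}]$ has a power in the range of Lemma \ref{window}. This is where the exponent $2/3$ comes from, and it allows us to pass to shorter ranges.

\begin{proposition}\label{count}
Let $2\leq X\leq C^{4/3}$ and $n\geq1$. Then
\begin{align}
\sum_{\fa\in\CP,\ N\fa\leq X}w(\fa)&\leq C^{o(1)}X^{1/2-\delta},\label{all}\\
\sum_{\fa\in\CP,\ N\fa\leq X,\ \omega(\fa)\leq n}w(\fa)&\leq(6\log C)^nX^{1/2-\delta}.\label{thin}
\end{align}
\end{proposition}
\begin{proof}
Let $\CA$ be the set over which either sum is taken, and let $n_0$ be the maximum of $\omega$ on $\CA$. Let $\Delta$ be the largest number of members of $\CA$ that divide one integral ideal of norm at most $C^{4/3}$.

Above each split prime of $F$, choose one of the two primes of $K$, uniformly and independently at random. Let $\CA'$ consist of the members of $\CA$ all of whose prime factors are chosen. A primitive ideal $\fa$ has this property with probability $2^{-\omega(\fa)}$. So for some choice,
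\[\sum_{\fa\in\CA}w(\fa)\leq2^{n_0}\sum_{\fa\in\CA'}w(\fa).\]
Any product of members of $\CA'$ is again primitive.

Let $k\geq1$ be least with $X^k\geq C^{2/3}$; then $X^k\leq C^{4/3}$. A given ideal is a product of $k$ members of $\CA'$ in at most $\Delta^k$ ways. By Lemmas \ref{average} and \ref{window},
\[\Big(\sum_{\fa\in\CA'}w(\fa)\Big)^k\leq\Delta^k\sum_{\fa\in\CP,\ N\fa\leq X^k}w(\fa)\leq\Delta^kX^{k(1/2-\delta)}.\]
Thus $\sum_{\fa\in\CA}w(\fa)\leq2^{n_0}\Delta X^{1/2-\delta}$. The divisor bound gives $2^{n_0}\Delta\leq C^{o(1)}$, which proves \eqref{all}. An ideal of norm at most $C^{4/3}$ is divisible by fewer than $2\log C$ prime powers. So in the second case $\Delta\leq(1+2\log C)^n$, which proves \eqref{thin}.
\end{proof}

\subsection{The approximate functional equation}
Put
\[Q=(2\pi)^{-[F:\BQ]}\big(|\operatorname{disc}K|\,N\ff\big)^{1/2},\qquad
g(s)=\prod_{v\mid\infty}\frac{\Gamma(s+(|k_v|+1)/2)}{\Gamma((|k_v|+1)/2)} .\]
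Then $Q\asymp C$ by \eqref{size}. For every $j\in J$, the function $Q^sg(s)L(1/2+s,\xi_j)$ is entire and is multiplied by $(-1)^r$ under $s\mapsto-s$.

An integral ideal prime to $\ff$ is uniquely a product $\fn\fa$, with $\fn$ an ideal of $\CO_F$ and $\fa\in\CP$. Hence
\[L(1/2+s,\xi_j)=L^\ff(1+2s,\eta)\sum_{\fa\in\CP}\xi_j(\fa)N\fa^{-1/2-s},\]
where $L^\ff$ omits the Euler factors at the primes below $\ff$. Set
\[\Phi(s)=g(s)L^\ff(1+2s,\eta),\qquad V(y)=\frac1{2\pi i}\int_{(1)}\Phi(s)y^{-s}\frac{ds}{s^{r+1}} .\]
Integrate $Q^sg(s)L(1/2+s,\xi_j)s^{-r-1}$ along $\operatorname{Re}s=1$, move the line to $\operatorname{Re}s=-1$, and use the functional equation. This gives
\begin{equation}\label{afe}
\tfrac12L^{(r)}(1/2,\xi_j)=\sum_{\fa\in\CP}\frac{\xi_j(\fa)}{N\fa^{1/2}}\,V(N\fa/Q).
\end{equation}

Let $V_0(y)$ be the residue of $\Phi(s)y^{-s}s^{-r-1}$ at $s=0$. We move the line in the definition of $V$ to $\operatorname{Re}s=b$, for any fixed $b>0$, or to $\operatorname{Re}s=-1/4$. The omitted Euler factors contribute at most $C^{o(1)}$ there, and we obtain
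\begin{equation}\label{V}
\begin{gathered}
V(y)\ll_by^{-b},\qquad |V(y)-V_0(y)|\leq C^{o(1)}y^{1/4},\\
|V_0(y)|\leq C^{o(1)}(1+|\log y|).
\end{gathered}
\end{equation}
In particular $|V(y)|\leq C^{o(1)}$ for $y\geq1/Q$.

\subsection{The mollifier}
We use the parameters
\[z=(\log C)^{8/\delta},\qquad \beta=\delta/32,\qquad Y=C^{1/4},\qquad Z=C^{\beta/16}.\]
Let $\CS$ be the set of primes $\fl$ of $F$ which split in $K$, are prime to $\ff$ and have norm at most $z$. Let $\CB$ be the finite set of squarefree ideals of $K$ supported above $\CS$. With $\mu$ the M\"obius function, define
\[\CM_j=\sum_{\fb\in\CB,\ N\fb\leq Y}\frac{\mu(\fb)\xi_j(\fb)}{N\fb^{1/2}},\qquad
\Sigma=\frac1{2|J|}\sum_{j\in J}L^{(r)}(1/2,\xi_j)\CM_j .\]
Our aim is to show that $\Sigma\neq0$.

For $\fa\in\CP$ and $\fb\in\CB$, let $n(\fa,\fb)$ be the norm of the primitive part of $\fa\bar\fb$. It lies between $N\fa/N\fb$ and $N\fa N\fb$. We have $\xi_j(\fl\CO_K)=\eta(\fl)=1$ for $\fl\in\CS$. So multiplying \eqref{afe} by $\CM_j$ and collecting terms by their primitive parts gives
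\[\tfrac12L^{(r)}(1/2,\xi_j)\CM_j=\sum_{\fa\in\CP}\kappa(\fa)\xi_j(\fa),\]
where
\[\kappa(\fa)=\sum_{\fb\in\CB,\ N\fb\leq Y}\frac{\mu(\fb)\,V(n(\fa,\fb)/Q)}{(N\fb\; n(\fa,\fb))^{1/2}} .\]
Let $\kappa_0(\fa)$ be the same sum with $V_0$ in place of $V$ and without the condition $N\fb\leq Y$.

\begin{lemma}\label{reduce}
We have
\[\Sigma=\kappa_0(\CO_K)+O\Big(\sum_{\fa\in\CP,\ 1<N\fa\leq Z}|\kappa_0(\fa)|\,w(\fa)\Big)+O\big(C^{o(1)}Z^{-\delta}\big).\]
\end{lemma}
\begin{proof}
We first show that, for $0\leq b\leq\beta$ and $N\fa\leq C^{4/3}$,
\begin{equation}\label{rankin}
\sum_{\fb\in\CB}\frac{N\fb^{\,b}}{(N\fb\; n(\fa,\fb))^{1/2}}\leq C^{o(1)}N\fa^{\,b-1/2}.
\end{equation}
The left side is $N\fa^{-1/2}$ times a product over $\fl\in\CS$. Write $\fl\CO_K=\fL\bar\fL$ and $\ell=N\fl$. The $\fl$-part of $\fb$ is $1$, $\fL$, $\bar\fL$ or $\fL\bar\fL$. The factor at $\fl$ is $1+2\ell^{b-1}+\ell^{2b-1}$ if $\fa$ is prime to $\fl$. Otherwise it is $1+\ell^b+\ell^{b-1}+\ell^{2b-1}\leq4\ell^b$. Since $z^{2\beta}=(\log C)^{1/2}$, the product is at most
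\[4^{\omega(\fa)}N\fa^{\,b}\exp\Big(3(\log C)^{1/2}\sum_{\fl\in\CS}N\fl^{-1}\Big)\leq C^{o(1)}N\fa^{\,b}.\]
This proves \eqref{rankin}. We now consider three ranges of $N\fa$.

If $N\fa>C^{4/3}$ and $N\fb\leq Y$, then $n(\fa,\fb)/Q\gg N\fa\,C^{-5/4}\geq N\fa^{1/16}$. By the first bound in \eqref{V}, these $\fa$ contribute $O(C^{-1})$ to $\Sigma$.

If $Z<N\fa\leq C^{4/3}$, then $|\kappa(\fa)|\leq C^{o(1)}N\fa^{-1/2}$ by \eqref{rankin} with $b=0$. We apply Lemma \ref{average} and then \eqref{all} on dyadic intervals. These $\fa$ contribute at most $C^{o(1)}Z^{-\delta}$.

If $N\fa\leq Z$ and $N\fb\leq Y$, then $n(\fa,\fb)/Q\ll C^{-1/2}$. So replacing $V$ by $V_0$ changes $\kappa(\fa)$ by at most $C^{-1/8+o(1)}$. For $N\fb>Y$ we have
\[|V_0(n(\fa,\fb)/Q)|\leq C^{o(1)}N\fb^{\,\beta/2}\leq C^{o(1)}Y^{-\beta/2}N\fb^{\,\beta}.\]
By \eqref{rankin} with $b=\beta$, including these $\fb$ costs at most $C^{-\beta/8+o(1)}$. Thus $|\kappa(\fa)-\kappa_0(\fa)|\leq C^{o(1)}Z^{-2}$ for each of the $O(Z)$ ideals in this range. One more use of Lemma \ref{average} finishes the proof.
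\end{proof}

\subsection{The main term}
By definition, $\kappa_0(\fa)$ is the residue at $s=0$ of $\Phi(s)Q^sD_\fa(s)s^{-r-1}$, where
\[D_\fa(s)=\sum_{\fb\in\CB}\mu(\fb)N\fb^{-1/2}n(\fa,\fb)^{-1/2-s}.\]
This is a finite Euler product. The part $\fa'$ of $\fa$ that is prime to $\CS$ contributes $(N\fa')^{-1/2-s}$. For $\fl\in\CS$ of norm $\ell$, put $t=\ell^{-1/2}$ and $u=\ell^{-1/2-s}$, and let $\ell^a$ be the norm of the $\fl$-part of $\fa$. The factor at $\fl$ is
\[(1+t^2)u^a-t\big(u^{|a-1|}+u^{a+1}\big)=
\begin{cases}1+t^2-2tu,&a=0,\\ u^{a-1}(u-t)(1-tu),&a\geq1.\end{cases}\]
At $s=0$ the first expression has value $1-\ell^{-1}$ and logarithmic derivative $2\log\ell/(\ell-1)$. The second vanishes there, with derivative $-(1-\ell^{-1})\ell^{-a/2}\log\ell$.

Put
\[B=L^\ff(1,\eta)\prod_{\fl\in\CS}(1-N\fl^{-1}).\]
Since $\eta$ is fixed and $L(1,\eta)>0$, we have $B\geq C^{-o(1)}$. The logarithmic derivatives at $0$ of $\Phi$ and of $D_{\CO_K}$ are both $O(\log\log C)$. Hence
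\begin{equation}\label{one}
\kappa_0(\CO_K)=(1+o(1))B(\log C)^r .
\end{equation}
For $1<N\fa\leq Z$ the same computation shows the following.
\begin{itemize}
\item If $\fa$ has no prime factor above $\CS$, then $\kappa_0(\fa)\ll B(\log C)^rN\fa^{-1/2}$.
\item If $r=1$ and $\fa$ has exactly one prime factor above $\CS$, of norm $\ell$ and with any multiplicity, then $\kappa_0(\fa)=-BN\fa^{-1/2}\log\ell$.
\item In all other cases $\kappa_0(\fa)=0$.
\end{itemize}

Suppose $z<N\fa\leq X\leq Z$ and $\kappa_0(\fa)\neq0$. Then at most one prime factor of $\fa$ has norm at most $z$. So $\omega(\fa)\leq n$ with $n=2\log X/\log z$, and
\[(6\log C)^n\leq(\log C)^{2n}=X^{\delta/2}.\]
Applying \eqref{thin} on dyadic intervals gives
\begin{equation}\label{two}
\sum_{\fa\in\CP,\ z<N\fa\leq Z}|\kappa_0(\fa)|\,w(\fa)\ll B(\log C)^rz^{-\delta/2}.
\end{equation}

Finally suppose $1<N\fa\leq z$ and $\kappa_0(\fa)\neq0$. Then $r=1$ and $\fa$ is a prime power. We use $w\leq1$ when $N\fa\leq\log C$, and \eqref{thin} with $n=1$ when $N\fa>\log C$. This gives
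\begin{equation}\label{three}
\sum_{\fa\in\CP,\ 1<N\fa\leq z}|\kappa_0(\fa)|\,w(\fa)\ll rB\log z\,\big((\log C)^{1/2}+(\log C)^{1-\delta}\big).
\end{equation}

As $\log z\ll\log\log C$, the right sides of \eqref{two} and \eqref{three} are $o(B(\log C)^r)$. So is the last error term of Lemma \ref{reduce}, because $B\geq C^{-o(1)}$ and $Z$ is a fixed power of $C$. By \eqref{one} we conclude that
\[\Sigma=(1+o(1))B(\log C)^r .\]
Therefore $\Sigma\neq0$ once $C$ exceeds an effectively computable bound, and $L^{(r)}(1/2,\xi_j)\neq0$ for some $j\in J$. This proves Proposition \ref{moment}. \qed

\end{document}
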